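\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\im}{Im}
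\numberwithin{equation}{section}

\title[Shrinking windows and existential closedness]{Translates of shrinking analytic windows and existential closedness for the modular function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the existential closedness conjecture for the modular function: on every free and broad subvariety of $\C^{2n}$, the points $(z_1,\ldots,z_n,j(z_1),\ldots,j(z_n))$ are Zariski dense. We also prove the analogous statement for finite volume quotients of the complex ball, and show that the image of an algebraic variety in such a quotient has totally geodesic topological closure. The solutions are found near the boundary of the symmetric space, in windows that shrink at the critical rate identified by Shah and Yang for translates of smooth curves.
\end{abstract}

\subjclass[2020]{Primary 11F03, 37A17; Secondary 11U09, 14G35}
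\keywords{Modular function, existential closedness, unipotent flow, Ax--Schanuel theorem, ball quotient}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Equations involving the modular function}
Let $\Hh^+$ be the upper half-plane and let $\Hh=\C\setminus\R$. Let $j$ be the modular function, extended to $\Hh$ by Schwarz reflection; equivalently, $j(-z)=j(z)$. The group $\GL(2,\Q)$ acts by M\"obius transformations. Let $n\geq1$ and $[n]=\{1,\ldots,n\}$. We denote the coordinates on $\C^{2n}$ by $z_1,\ldots,z_n,w_1,\ldots,w_n$, and put
\[
\cE_n=\{(z,w)\in\Hh^n\times\C^n: w_i=j(z_i),\ \forall i\in[n]\}.
\]

\begin{definition}
An irreducible algebraic variety $V\subset\C^{2n}$ is \emph{broad} if, for every $I\subset[n]$, its projection to the coordinates $(z_i,w_i)_{i\in I}$ has dimension at least $|I|$. We call $V$ \emph{$z$-free} if no $z_i$ is constant on $V$, and no relation $z_k=gz_i$ with $i\neq k$ and $g\in\GL(2,\Q)$ holds on $V$. It is \emph{free} if, in addition, no $w_i$ is constant on $V$ and no modular equation $\Phi_N(w_i,w_k)=0$ with $i\ne k$ holds on $V$.
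\end{definition}

The existential closedness conjecture for $j$ predicts that every free and broad variety meets $\cE_n$, indeed in a Zariski dense set; see Aslanyan and Kirby \cite{AK} and the survey \cite{As}. It is the modular counterpart of Zilber's exponential-algebraic closedness conjecture \cite{Zi}.

\begin{theorem}\label{thm:main}
Let $V\subset\C^{2n}$ be an irreducible variety which is broad and $z$-free. Then $V\cap\cE_n$ is Zariski dense in $V$.
\end{theorem}

This proves the conjecture, and shows that the freeness conditions on the $w_i$ are not needed.

Eterovi\'c and Herrero \cite{EH} treated the varieties whose projection to the $z$-coordinates is dominant. Gallinaro \cite{Ga} used Ratner's theorem to treat products $\Theta\times W$ in which $\Theta$ is defined by real M\"obius relations. Aslanyan and Kirby \cite{AK} proved a version in which the graph of $j$ is blurred by a dense group, and Aslanyan, Eterovi\'c and Kirby \cite{AEK} proved the analogue for differential fields. To our knowledge the general case was open. In \cite{Et}, Eterovi\'c shows that Zariski density, together with the modular Schanuel and Zilber--Pink conjectures, yields generic solutions.

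\begin{remark}[Both half-planes are needed]
Choose a disc $\Delta$, relatively compact in $\Hh^+$, on which $j(z)\ne z$. Choose a M\"obius map $M$ with $M(\Delta)=\Hh^+$; it is not real. The surface in $\C^4$ defined by $z_2=Mz_1$ and $w_1=z_1$ is free and broad, and it meets $(\Hh^+)^2\times\C^2$. But $z_2\in\Hh^+$ forces $z_1\in\Delta$, so none of its points in $\cE_2$ has $z_2\in\Hh^+$.
\end{remark}

\begin{remark}
There is a further conjecture which also involves $j'$ and $j''$; see \cite{As}, and \cite{AEM} for one variable. We do not address it.
\end{remark}

\subsection{Algebraic flows on ball quotients}
Let $\B\subset\C^m$ be the unit ball, let $\Lambda$ be a torsion-free lattice in $\PU(m,1)$, not necessarily arithmetic, and let $\pi:\B\to S=\Lambda\backslash\B$ be the quotient map. Then $S$ is a smooth quasi-projective variety \cite{Mok12}. A \emph{sub-ball} is an intersection of positive dimension of $\B$ with a complex affine subspace. We call it \emph{special} if its stabilizer in $\Lambda$ acts on it with finite covolume.

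\begin{theorem}\label{thm:ball}
Let $\Theta\subset\C^m$ be an irreducible algebraic variety of positive dimension which meets $\B$.
\begin{enumerate}
\item There is a special sub-ball $M\supset\Theta\cap\B$ such that the closure of $\pi(\Theta\cap\B)$ in the usual topology is $\pi(M)$.
\item Suppose that $\Theta\cap\B$ lies in no special sub-ball other than $\B$. Let $V\subset\C^m\times S$ be an irreducible variety with $\dim V\geq m$ whose projection to $\C^m$ has Zariski closure $\Theta$. Then the points of $V$ of the form $(z,\pi(z))$ are Zariski dense in $V$.
\end{enumerate}
\end{theorem}

Ullmo and Yafaev \cite{UY} posed the problem of describing such topological closures in Shimura varieties, and solved it for totally geodesic $\Theta$. Part (1) solves it for ball quotients; the Zariski closure was determined by Mok \cite{Mok19}. Part (2) is existential closedness for $\pi$. That question was raised for Shimura varieties by Eterovi\'c and Zhao \cite{EZ}, whose results include the case of a dominant projection.

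\subsection{Limits of translates of shrinking windows}
Both theorems rest on an idea of Shah and Yang \cite{SY}; see also \cite{SY18}. To study the translates of a curve by an expanding diagonal element, they restrict the curve to a window of size $e^{-t}$ about a point, on which it may be replaced by a Taylor polynomial. At this critical size the translates still equidistribute, for all but countably many base points. We need the following holomorphic form of this phenomenon, in which $T$ plays the role of $e^t$. Let $G=\PSL(2,\R)$ and $\Gamma=\PSL(2,\Z)$.

\begin{theorem}\label{thm:window}
Let $f_1,\ldots,f_r$ be holomorphic functions near $s\in\R^p$ which are real at real points. Suppose that $f_1(s),\ldots,f_r(s)$ are irrational and lie in distinct $\GL(2,\Q)$-orbits. Let $v\in\R^p$ be such that $\lambda_i:=df_i(s)v>0$ for all $i$, and put $\ell_i=\lambda_i^{-1}df_i(s)$. Then for any $g_1,\ldots,g_r\in G$ there exist $T_\nu\to\infty$ and $\gamma_{i,\nu}\in\Gamma$ such that
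\begin{equation}\label{eq:window}
\lim_{\nu\to\infty}\gamma_{i,\nu}\,f_i\bigl(s-T_\nu^{-1}v+T_\nu^{-2}\zeta\bigr)=g_i\,\ell_i(\zeta),\qquad 1\le i\le r,
\end{equation}
locally uniformly on $\{\zeta\in\C^p:\im\ell_i(\zeta)>0,\ \forall i\}$.
\end{theorem}

Thus, near a real point, $\Gamma^r$ can imitate any element of $G^r$. For fixed arcs of analytic curves, related equidistribution results in products are due to L.~Yang \cite{Ya}.

\subsection{Organization of the paper}
The proof of Theorem~\ref{thm:main} has three steps:
\begin{enumerate}
\item order the coordinates so that each equation $w_i=j(z_i)$ either has $z_i$ as a new parameter, or has $z_i$ determined by the earlier parameters;
\item make the parameters $z_i$ real, and solve by substitution every equation whose $z_i$ is not then real;
\item solve the remaining equations together, in a shrinking window.
\end{enumerate}
In Section~\ref{sec:window} we prove Theorem~\ref{thm:window} and derive the local result needed for (3). Step (1) is carried out in Section~\ref{sec:basis}. In Section~\ref{sec:family} we carry out (2), using the Ax--Schanuel theorem to keep the construction generic, and complete the proof. Theorem~\ref{thm:ball} is proved in Section~\ref{sec:ball}.

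\section{Shrinking windows at a real point}\label{sec:window}

We use the following case of Ratner's equidistribution theorem.

\begin{theorem}[{\cite{Ra91}}]\label{thm:ratner}
Let $\Lambda$ be a lattice in a connected Lie group $L$, and let $\{u_T\}$ be an $\mathrm{Ad}$-unipotent one-parameter subgroup of $L$. There is a closed connected subgroup $H\supset\{u_T\}$ such that $\Lambda H$ is closed, $\Lambda\cap H$ is a lattice in $H$, and $\{\Lambda u_T:T\ge0\}$ is equidistributed in $\Lambda\backslash\Lambda H$. In particular, every $h\in H$ is a limit of elements $\gamma_\nu u_{T_\nu}$ with $\gamma_\nu\in\Lambda$ and $T_\nu\to\infty$.
\end{theorem}

We also use a standard consequence of the inverse function theorem and Cauchy's estimates.

\begin{lemma}\label{lem:stable}
Let $\Psi_\nu\to\Psi$ be holomorphic maps to $\C^N$ which converge uniformly near $a\in\C^N$. If $\Psi(a)=0$ and $\det D\Psi(a)\neq0$, then for large $\nu$ the map $\Psi_\nu$ has a zero $a_\nu$, and $a_\nu\to a$.
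\end{lemma}

\subsection{Motivation}
For $\eta\ne0$ we have
\[
\begin{bmatrix}e^t&0\\0&e^{-t}\end{bmatrix}
\begin{bmatrix}1&e^{-t}\eta\\0&1\end{bmatrix}
=\begin{bmatrix}0&\eta\\-\eta^{-1}&e^{-t}\end{bmatrix}
\begin{bmatrix}1&0\\e^t\eta^{-1}&1\end{bmatrix}.
\]
Up to a convergent factor, the translate of a window of the critical size is therefore a long piece of a single orbit of the opposite unipotent group. Geometrically, it follows a horocycle based at the center of the window. Such a horocycle is at height about $T^{-2}$ when it is at distance about $T^{-1}$ from its base point. So a Taylor error of size $T^{-3}$ is negligible in the hyperbolic metric.

\subsection{Products of horocycles}
Let $u(T)\in G$ be the map $\tau\mapsto\tau+T$. The next lemma is a form of the rigidity of horocycle joinings \cite{Ra83}.

\begin{lemma}\label{lem:dense}
Let $b_1,\ldots,b_r\in G$. Suppose that the points $\xi_i=b_i\infty$ are irrational real numbers in distinct $\GL(2,\Q)$-orbits. Then for any $g_1,\ldots,g_r\in G$ there exist $T_\nu\to\infty$ and $\gamma_{i,\nu}\in\Gamma$ such that $\gamma_{i,\nu}b_iu(T_\nu)\to g_i$ for all $i$.
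\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:ratner} to $\Gamma^r\subset G^r$ and $u_T=(b_iu(T)b_i^{-1})_i$. It suffices to show that $H=G^r$.

Let $H_i$ and $\Delta_i\subset\Gamma$ be the $i$-th projections of $H$ and of $H\cap\Gamma^r$. The group $H_i$ is connected and contains the unipotent group $U_i$ fixing $\xi_i$. So it is $U_i$, the stabilizer of $\xi_i$, or $G$. Moreover $\Delta_i$ is a lattice in $H_i$, because $\Delta_i\backslash H_i$ is an equivariant quotient of $(H\cap\Gamma^r)\backslash H$. The stabilizer of $\xi_i$ is not unimodular, and $U_i\cap\Gamma$ is trivial since $\xi_i$ is irrational. Hence $H_i=G$, and $\Delta_i$ has finite index in $\Gamma$.

Suppose that $H\ne G^r$. The Lie algebra of $G$ is simple. So by Goursat's lemma there are $i\neq k$ and $c\in\PGL(2,\R)$ such that $h_k=ch_ic^{-1}$ for all $h\in H$. Then $c\Delta_ic^{-1}=\Delta_k$. Thus $c$ preserves the set $\Q\cup\{\infty\}$ of cusps, and so $c\in\PGL(2,\Q)$. Also $cU_ic^{-1}=U_k$, which gives $c\xi_i=\xi_k$. This is a contradiction.
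\end{proof}

\subsection{Proof of Theorem~\ref{thm:window}}
Put $\xi_i=f_i(s)$, $q_i=\frac12d^2f_i(s)(v,v)\in\R$, and
\[
x(T,\zeta)=s-T^{-1}v+T^{-2}\zeta.
\]
By Taylor's formula, uniformly for $\zeta$ in a compact set,
\[
f_i(x(T,\zeta))=\xi_i-\lambda_iT^{-1}+\bigl(\lambda_i\ell_i(\zeta)+q_i\bigr)T^{-2}+O(T^{-3}).
\]
Therefore
\[
\frac{\lambda_i}{\xi_i-f_i(x(T,\zeta))}=T+\ell_i(\zeta)+\frac{q_i}{\lambda_i}+O(T^{-1}).
\]
Define $b_i(\tau)=\xi_i-\lambda_i/(\tau+q_i/\lambda_i)$. Then $b_i\in G$, since $\lambda_i>0$, and $b_i\infty=\xi_i$. The last formula reads
\[
f_i(x(T,\zeta))=b_iu(T)\bigl(\ell_i(\zeta)+O(T^{-1})\bigr).
\]
Now \eqref{eq:window} follows from Lemma~\ref{lem:dense}. \qed

\subsection{Solving equations in a window}

\begin{proposition}\label{prop:local}
Let $P\neq\emptyset$ and $R$ be disjoint finite sets, $s\in\R^P$ and $y^0\in(\Hh^+)^R$. For $i\in P\cup R$, let $f_i(x)$ be holomorphic near $s$ and real at real points, and let $\omega_i(x,y)$ be holomorphic near $(s,y^0)$ with values in $\Hh^+$. Suppose that
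\begin{enumerate}
\item $f_i(x)=x_i$ for $i\in P$, and $\omega_i(x,y)=y_i$ for $i\in R$;
\item $df_i(s)\ne0$ for all $i$;
\item the numbers $f_i(s)$ are irrational and lie in distinct $\GL(2,\Q)$-orbits.
\end{enumerate}
Then every neighborhood of $(s,y^0)$ contains a point $(x,y)$ such that
\[
f_i(x)\in\Hh\quad\text{and}\quad j(f_i(x))=j(\omega_i(x,y)),\qquad\forall i\in P\cup R.
\]
\end{proposition}

\begin{proof}
Pick $v\in(0,\infty)^P$ with $df_i(s)v\neq0$ for all $i$. Since $j$ is even, we may replace $f_i$ by $-f_i$ for any $i\in R$. So we assume that $df_i(s)v>0$ for all $i$. Let $\ell_i$ be as in Theorem~\ref{thm:window} and let $\zeta^0=\sqrt{-1}\,v$. Then $\ell_i(\zeta^0)=\sqrt{-1}$ for all $i$, and $\ell_i(\zeta)=\zeta_i/v_i$ for $i\in P$.

For $g_i\in G$ with $g_i(\sqrt{-1})=\omega_i(s,y^0)$, consider
\[
\Psi(\zeta,y)=\bigl(g_i\ell_i(\zeta)-\omega_i(s,y)\bigr)_{i\in P\cup R}.
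\]
It vanishes at $(\zeta^0,y^0)$. Its Jacobian determinant there is a polynomial $J$ in the numbers $a_i=g_i'(\sqrt{-1})$, whose coefficients do not depend on the $g_i$. If we put $a_i=0$ for all $i\in R$, then by (1) the Jacobian matrix becomes block triangular, with determinant $\pm\prod_{i\in P}a_i/v_i$. So $J$ is not the zero polynomial.

Composing $g_i$ with rotations about $\sqrt{-1}$, we can move each $a_i$ independently around a circle of positive radius. A nonzero polynomial does not vanish identically on a product of circles. Hence we can fix the $g_i$ so that $J\neq0$.

Let $T_\nu$ and $\gamma_{i,\nu}$ be given by Theorem~\ref{thm:window}. Then
\[
\Psi_\nu(\zeta,y):=\bigl(\gamma_{i,\nu}f_i(x(T_\nu,\zeta))-\omega_i(x(T_\nu,\zeta),y)\bigr)_{i\in P\cup R}
\]
converges to $\Psi$ uniformly near $(\zeta^0,y^0)$. By Lemma~\ref{lem:stable}, it has zeros $(\zeta^\nu,y^\nu)\to(\zeta^0,y^0)$. Put $x^\nu=x(T_\nu,\zeta^\nu)$. Then $(x^\nu,y^\nu)\to(s,y^0)$, and $\gamma_{i,\nu}f_i(x^\nu)=\omega_i(x^\nu,y^\nu)\in\Hh^+$ for all $i$. Since $j$ is $\Gamma$-invariant, these points have the required property.
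\end{proof}

\section{Triangular transcendence bases}\label{sec:basis}

Let $V\subset\C^{2n}$ be irreducible and broad, $d=\dim V$ and $K=\C(V)$. We regard $z_i$ and $w_i$ as elements of $K$. By Rado's theorem on transversals, one can choose $t_i\in\{z_i,w_i\}$ for each $i$ so that the $t_i$ are algebraically independent. We need a choice with an additional triangular property.

\begin{proposition}\label{prop:basis}
After a permutation of $[n]$, there is a transcendence basis $t_1,\ldots,t_d$ of $K$ over $\C$ such that for each $i\le n$ one of the following holds:
\begin{enumerate}
\item[(a)] $t_i=z_i$;
\item[(b)] $t_i=w_i$, and $z_i$ is algebraic over $\C(t_1,\ldots,t_{i-1})$.
\end{enumerate}
\end{proposition}

\subsection{Notation}
For a field $\C\subset F\subset K$ and $J\subset[n]$, define
\[
F\langle J\rangle=F(z_i,w_i:i\in J),\qquad \delta_F(J)=\td_FF\langle J\rangle-|J|.
\]
This is the usual predimension; compare \cite{Zi}. Broadness says that $\delta_\C\geq0$. The submodularity of transcendence degree gives
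\begin{equation}\label{eq:submod}
\delta_F(J\cap J')+\delta_F(J\cup J')\le\delta_F(J)+\delta_F(J').
\end{equation}

\begin{lemma}\label{lem:step}
Let $\emptyset\ne I\subset[n]$, and suppose that $\delta_F(J)\ge0$ for all $J\subset I$. Then there exist $l\in I$ and $t\in K$, transcendental over $F$, such that
\begin{enumerate}
\item either $t=z_l$, or else $t=w_l$ and $z_l$ is algebraic over $F$;
\item $\delta_{F(t)}(J)\geq0$ for all $J\subset I\setminus\{l\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t$ transcendental over $F$, property (2) is equivalent to
\begin{equation}\label{eq:need}
\td_FF\langle J\rangle(t)\geq|J|+1,\qquad\forall J\subset I\setminus\{l\}.
\end{equation}

First suppose that $z_l$ is algebraic over $F$ for some $l\in I$. Put $t=w_l$. It is transcendental over $F$ because $\delta_F(\{l\})\geq0$. The left side of \eqref{eq:need} equals $\td_FF\langle J\cup\{l\}\rangle$, which is at least $|J|+1$.

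Now suppose that every $z_l$ with $l\in I$ is transcendental over $F$. Call $J\subset I$ \emph{tight} if $J\neq\emptyset$ and $\delta_F(J)=0$. If there is a tight set, choose a minimal one, $J_0$, and pick $l\in J_0$. Otherwise pick any $l\in I$. Put $t=z_l$.

Then \eqref{eq:need} is clear unless $J$ is tight. If $J\subset I\setminus\{l\}$ is tight, then \eqref{eq:submod} gives $\delta_F(J\cap J_0)=\delta_F(J\cup J_0)=0$. Since $l\notin J$, the minimality of $J_0$ forces $J\cap J_0=\emptyset$. Therefore
\[
\td_FF\langle J\cup J_0\rangle=|J|+|J_0|=\td_FF\langle J\rangle+\td_FF\langle J_0\rangle.
\]
So $F\langle J\rangle$ and $F\langle J_0\rangle$ are algebraically independent over $F$. As $z_l\in F\langle J_0\rangle$ is transcendental over $F$, it is transcendental over $F\langle J\rangle$. This gives \eqref{eq:need}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:basis}}
Start with $F=\C$ and $I=[n]$. Apply Lemma~\ref{lem:step} $n$ times, each time replacing $(F,I)$ by $(F(t),I\setminus\{l\})$. Number the indices in the order in which they are removed. We obtain algebraically independent elements $t_1,\ldots,t_n$ satisfying (a) or (b), and we extend them to a transcendence basis. \qed

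\section{Generic analytic families of partial solutions}\label{sec:family}

In this section $V$ is broad and $z$-free, and $t_1,\ldots,t_d$ is as in Proposition~\ref{prop:basis}. We use the Ax--Schanuel theorem of Pila and Tsimerman, in the form without derivatives.

\begin{theorem}[{\cite{PT}}]\label{thm:AS}
Let $f_1,\ldots,f_r$ be nonconstant holomorphic maps from a polydisc to $\Hh$. Suppose that $f_k\neq gf_i$ for all $i\ne k$ and $g\in\GL(2,\Q)$. Let $\rho$ be the generic rank of the Jacobian matrix of $(f_1,\ldots,f_r)$. Then
\[
\td_\C\C(f_1,\ldots,f_r,j\circ f_1,\ldots,j\circ f_r)\geq r+\rho.
\]
\end{theorem}

The result is stated in \cite{PT} for $\Hh^+$. The form above follows on replacing some of the $f_i$ by $-f_i$.

\subsection{Notation}\label{sec:box}
A \emph{box} is a product $D$ of open discs, with coordinates divided into two groups $x$ and $y$. The discs of the $x$-coordinates are centered on $\R$, and those of the $y$-coordinates lie in $\Hh^+$. Let $D_\R=\{(x,y)\in D:x\text{ is real}\}$, and let $\cM(D)$ be the field of fractions of the ring of holomorphic functions on $D$. To \emph{shrink} $D$ is to replace it by a smaller box. We will use three facts.

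\begin{enumerate}
\item[(B1)] The zeros of a nonzero holomorphic function on $D$ form a closed nowhere dense subset of $D_\R$. So countably many such functions are simultaneously nonzero at some point of $D_\R$. Also, any finitely many nonzero elements of $\cM(D)$ become holomorphic and nowhere zero after shrinking $D$.
\item[(B2)] If $F'/F$ is a finite extension, then after shrinking $D$, any embedding $F\to\cM(D)$ extends to $F'$. Indeed, by (B1) we may assume that the minimal polynomial of a primitive element has holomorphic coefficients and nowhere vanishing discriminant. It then has a holomorphic root on $D$.
\item[(B3)] A holomorphic function $f$ on $D$ which is real on $D_\R$ depends only on $x$. Indeed, for real $x$ the function $f(x,\cdot)$ is holomorphic and real, hence constant. So the $y$-derivatives of $f$ vanish on $D_\R$, and hence on $D$.
\end{enumerate}

\subsection{Construction of the family}

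\begin{proposition}\label{prop:family}
There exist a partition $[n]=P\sqcup R\sqcup E$ with $P\ne\emptyset$, a box $D$ with coordinates $x_i$ $(i\in P)$ and $y_i$ $(i\in R$ or $n<i\le d)$, and a $\C$-embedding $\sigma:K\to\cM(D)$ with the following properties.
\begin{enumerate}
\item[(P)] If $i\in P$, then $\sigma z_i=x_i$.
\item[(R)] If $i\in R$, then $\sigma z_i$ is holomorphic and real on $D_\R$, and $\sigma w_i=j(y_i)$.
\item[(E)] If $i\in E$, then $\sigma z_i$ is holomorphic with values in $\Hh$, and $\sigma w_i=j\circ\sigma z_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F_i$ be the algebraic closure of $\C(t_1,\ldots,t_i)$ in $K$. Then $F_0=\C$, $F_d=K$, and $F_i$ is finite over $F_{i-1}(t_i)$. We construct $\sigma$ on $F_i$ by induction on $i$, starting with a box with no coordinates. Properties (P), (R) and (E) persist when the box is shrunk or a coordinate is added.

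Suppose that $\sigma:F_{i-1}\to\cM(D)$ has been constructed. By (B2), it suffices to choose a value $\sigma t_i$ which is transcendental over $\sigma(F_{i-1})$.

If $i>n$, we add a coordinate $y_i$ and put $\sigma t_i=y_i$. If $i\le n$ and (a) holds, we put $i$ in $P$, add a coordinate $x_i$, and put $\sigma t_i=x_i$. This case occurs for $i=1$, because $z_1$ is nonconstant. So $P\ne\emptyset$.

Suppose that (b) holds. Then $z_i\in F_{i-1}$. Shrink $D$ so that $f_i:=\sigma z_i$ is holomorphic. If $f_i$ is real on $D_\R$, we put $i$ in $R$, add a coordinate $y_i$, and put $\sigma t_i=j(y_i)$.

In the three cases so far, $\sigma t_i$ is a nonconstant function of a new coordinate. So it is transcendental over $\sigma(F_{i-1})$.

In the remaining case $f_i$ is nonreal at some point of $D_\R$. We shrink $D$ about that point so that $f_i(D)\subset\Hh$. Then we put $i$ in $E$ and put $\sigma t_i=j\circ f_i$.

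\begin{claim}\label{claim:trans}
The function $j\circ f_i$ is transcendental over $\sigma(F_{i-1})$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $E'$ be the set of indices assigned to $E$ so far, including $i$. For $e\in E'$ put $f_e=\sigma z_e$. Each index below $i$ either belongs to $E'$ or has contributed one coordinate to $D$. So $D$ has dimension $N=i-|E'|$.

All the $z_e$ with $e\in E'$ lie in $F_{i-1}$, on which $\sigma$ is injective. Since $V$ is $z$-free, the $f_e$ satisfy the hypotheses of Theorem~\ref{thm:AS}. So the field $L=\C(f_e,j\circ f_e:e\in E')$ satisfies
\[
\td_\C L\geq|E'|+\rho,
\]
where $\rho$ is the dimension of the $\cM(D)$-span $\Omega$ of the differentials $df_e$. The differential of every element of $L$ lies in $\Omega$.

Each of the $N$ functions $\sigma t_k$, with $k<i$ and $k\notin E'$, is a nonconstant function of its own coordinate. So their differentials are linearly independent over $\cM(D)$, and we can choose $N-\rho$ of them whose differentials are independent modulo $\Omega$. These $N-\rho$ functions are algebraically independent over $L$, since differentiating a relation of minimal degree would give a linear relation modulo $\Omega$.

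The field $\sigma(F_{i-1})(j\circ f_i)$ contains $L$ and these functions. Its transcendence degree over $\C$ is therefore at least $|E'|+\rho+(N-\rho)=i$. As $\td_\C\sigma(F_{i-1})=i-1$, the claim follows.
\end{proof}

This completes the induction, and the proof of the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $Q$ be a polynomial which does not vanish identically on $V$. We must find a point of $V\cap\cE_n$ at which $Q\neq0$.

Take $P,R,E,D$ and $\sigma$ from Proposition~\ref{prop:family}. Shrink $D$ so that all the $\sigma z_i$ and $\sigma w_i$ are holomorphic, and $\sigma Q$ is nowhere zero. Then
\[
\phi=(\sigma z_1,\ldots,\sigma z_n,\sigma w_1,\ldots,\sigma w_n)
\]
maps $D$ holomorphically into $V\setminus\{Q=0\}$. By (E), the equations $w_i=j(z_i)$ with $i\in E$ hold on all of $\phi(D)$.

Next we arrange that for each $i\in P\cup R$,
\[
\sigma w_i=j\circ\omega_i\quad\text{for some holomorphic }\omega_i:D\to\Hh^+.
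\]
For $i\in R$, take $\omega_i=y_i$. For $i\in P$ with $\sigma w_i$ constant, take a constant $\omega_i$. For the other $i\in P$, shrink $D$ so that $\sigma w_i$ omits $0$ and $1728$, and lift it through $j$, which is a covering over $\C\setminus\{0,1728\}$.

For $i\in P\cup R$ put $f_i=\sigma z_i$. By (P), (R) and (B3), it depends only on $x$ and is real for real $x$. Since $\sigma$ is injective and $V$ is $z$-free, none of the following countably many holomorphic functions is identically zero:
\[
f_i-c_0\quad(c_0\in\Q),\qquad
(cf_i+c')f_k-(af_i+a')\quad\Bigl(i\ne k,\ \begin{bmatrix}a&a'\\c&c'\end{bmatrix}\in\GL(2,\Q)\Bigr).
\]
Each $f_i$ also has a partial derivative which is not identically zero. By (B1), we can choose a point of $D_\R$ at which all these functions are nonzero.

Keep the coordinates $y_i$ with $i>n$ fixed at their values at this point, and write $(s,y^0)$ for its other coordinates. The hypotheses of Proposition~\ref{prop:local} are then satisfied. It provides a point of $D$ at which $f_i\in\Hh$ and $j(f_i)=j(\omega_i)=\sigma w_i$ for all $i\in P\cup R$. The image of this point under $\phi$ lies in $V\cap\cE_n$, and $Q$ does not vanish there. \qed

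\section{Shrinking windows on the boundary of the ball}\label{sec:ball}

Let $\Theta$ be as in Theorem~\ref{thm:ball} and $k=\dim\Theta$. We use the following facts from Chen and Greenberg \cite[\S2.5, \S4.4]{CG}. A complete totally geodesic submanifold of $\B$ of positive dimension is a sub-ball or is totally real. A closed connected subgroup $H\subset\PU(m,1)$ with no fixed point in $\overline\B$ has an orbit $M$ which is such a submanifold, and if $M=\B$ then $H=\PU(m,1)$.

\subsection{Choice of the base point}

\begin{lemma}\label{lem:point}
Given countably many proper subvarieties of $\Theta$, there is a smooth point $p$ of $\Theta$, outside all of them, at which $\Theta$ meets $\partial\B$ transversally.
\end{lemma}

\begin{proof}
Let $\varrho(z)=|z|^2-1$. The smooth locus of $\Theta$ is connected, unbounded and meets $\B$. So its open subset $\{\varrho<0\}$ has a boundary point. In a chart about that point, choose a ball which lies in $\{\varrho<0\}$ and touches $\{\varrho=0\}$. Since $\varrho$ is subharmonic in the chart, Hopf's lemma shows that $d(\varrho|_\Theta)\neq0$ at the point of contact. Near this point $\Theta\cap\partial\B$ is a transversal intersection, and so a real hypersurface in $\Theta$. A proper subvariety of $\Theta$ has real codimension at least $2$, and hence meets this hypersurface in a null set.
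\end{proof}

Every nontrivial element of $\Lambda$ has one or two fixed points in $\overline\B$. So the set $\mathcal F$ of these fixed points is countable. The points of $\mathcal F$ are dense in the boundary of any special sub-ball, so its affine span is spanned by finitely many of them. Hence there are only countably many special sub-balls.

We fix $p$ as in Lemma~\ref{lem:point} such that
\begin{enumerate}
\item[(i)] $p\notin\mathcal F$;
\item[(ii)] every special sub-ball whose closure contains $p$ contains $\Theta\cap\B$.
\end{enumerate}
We may also require $p$ to lie in any given nonempty Zariski open subset of $\Theta$.

\subsection{The window at $p$}
Choose projective coordinates $(\alpha,\beta)\in\C\times\C^{m-1}$ in which $\B=\{\im\alpha>|\beta|^2\}$ and $p=(0,0)$. By transversality, $d\alpha\neq0$ on $T_p\Theta$. So near $p$ we can parametrize $\Theta$ by $(\alpha,\upsilon')\in\C\times\C^{k-1}$, with
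\[
\beta=\alpha b+A\upsilon'+O(|\alpha|^2+|\upsilon'|^2),
\]
where $b\in\C^{m-1}$ and $A$ is an injective linear map. For $\zeta=(\tau,\upsilon)\in\C\times\C^{k-1}$ and large $T$, let $\theta_T(\zeta)\in\Theta$ be the point with
\[
\alpha=-(T+\tau)^{-1},\qquad\upsilon'=(T+\tau)^{-1}\upsilon.
\]
Then $\theta_T(\zeta)\to p$ as $T\to\infty$.

Now pass to the coordinates $(-1/\alpha,-\beta/\alpha)$. In them $\B$ is defined by the same inequality, and $p$ is at infinity. Let $u_T$ be translation by $T$ in the first coordinate. Then $U=\{u_T\}$ is a unipotent subgroup of $\PU(m,1)$, and its only fixed point in $\overline\B$ is $p$. Substituting, we obtain, locally uniformly in $\zeta$,
\begin{equation}\label{eq:ballwindow}
u_{-T}\,\theta_T(\zeta)=\iota(\zeta)+O(T^{-1}),\qquad\text{where }\iota(\tau,\upsilon)=(\tau,A\upsilon-b).
\end{equation}
Fix $\zeta^0$ with $o:=\iota(\zeta^0)\in\B$. Let $H$ be given by Theorem~\ref{thm:ratner} for $\Lambda$ and $U$. By \eqref{eq:ballwindow}, for every $h\in H$ there exist $T_\nu\to\infty$ and $\gamma_\nu\in\Lambda$ such that
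\begin{equation}\label{eq:balllimit}
\gamma_\nu\,\theta_{T_\nu}(\zeta)\to h\,\iota(\zeta)\quad\text{uniformly near }\zeta^0.
\end{equation}

\begin{claim}\label{claim:M}
The orbit $M=Ho$ is a special sub-ball containing $\Theta\cap\B$. If $M=\B$, then $H=\PU(m,1)$.
\end{claim}

\begin{proof}
The group $H$ is noncompact, so its lattice $\Lambda\cap H$ is nontrivial. By (i), $H$ does not fix $p$. Since $U\subset H$, it has no fixed point in $\overline\B$. Let $M$ be a totally geodesic orbit of $H$.

Then $M$ contains an orbit of $U$, which is a horocycle based at $p$ in a one-dimensional sub-ball. The intersection of $M$ with this sub-ball is totally geodesic, so it is the whole sub-ball. Hence $M$ is not totally real. Thus $M$ is a sub-ball, and $p\in\overline M$.

As $\Lambda\cap H$ is a lattice in $H$, the sub-ball $M$ is special. By (ii), $\Theta\cap\B\subset M$. Since $M$ is $U$-invariant and closed in $\B$, it contains $o$ by \eqref{eq:ballwindow}. So $M=Ho$. The last assertion is among the facts recalled above.
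\end{proof}

\subsection{Proof of Theorem~\ref{thm:ball}}
(1) The set $\pi(M)=\pi(Ho)$ is closed, because $\Lambda H$ is closed and the map $\Lambda g\mapsto\pi(go)$ is proper. It contains $\pi(\Theta\cap\B)$ by Claim~\ref{claim:M}. By \eqref{eq:balllimit} at $\zeta=\zeta^0$, each of its points is a limit of points of $\pi(\Theta\cap\B)$.

(2) Let $Z$ be a proper closed subvariety of $V$. Choose a nonempty Zariski open set $V^0\subset V\setminus Z$, consisting of smooth points, which projects submersively to the smooth locus of $\Theta$. We may assume that $p$ lies in its image. By the hypothesis and Claim~\ref{claim:M}, $H=\PU(m,1)$.

The fibers of $V^0\to\Theta$ have dimension at least $m-k$. So there is a holomorphic map $\omega(\theta,y)\in\B$, defined for $\theta\in\Theta$ near $p$ and $y\in\C^{m-k}$ near $0$, such that
\[
(\theta,\pi(\omega(\theta,y)))\in V^0,\quad\text{and}\quad\omega(p,\cdot)\text{ is an immersion}.
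\]
The group $H$ is transitive on $\B$, and the stabilizer of a point is transitive on the complex $k$-planes in its tangent space. So we can choose $h\in H$ with $ho=\omega(p,0)$ such that $h\circ\iota$ and $\omega(p,\cdot)$ are transversal at this point. In the original coordinates of $\C^m$, the map
\[
\Psi(\zeta,y)=h\,\iota(\zeta)-\omega(p,y)
\]
then has a nondegenerate zero at $(\zeta^0,0)$. By \eqref{eq:balllimit}, it is the uniform limit near that point of
\[
\Psi_\nu(\zeta,y)=\gamma_\nu\theta_{T_\nu}(\zeta)-\omega(\theta_{T_\nu}(\zeta),y).
\]
By Lemma~\ref{lem:stable}, $\Psi_\nu$ has a zero $(\zeta,y)$ for large $\nu$. The point $z=\theta_{T_\nu}(\zeta)$ lies in $\B$ and satisfies $\pi(z)=\pi(\omega(z,y))$. Hence $(z,\pi(z))\in V\setminus Z$. \qed

\end{document}
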